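\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\SR}{\mathsf{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ptau}{{}^{p}\tau}
\newcommand{\pH}{{}^{p}\mathcal{H}}

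\begin{document}
\title[P=W via a moving pole]{The P=W conjecture for $\GL_n$ via a moving pole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the $P=W$ conjecture for $\GL_n$, in every rank and
every genus $g\geq 2$. We let the Higgs field acquire a simple pole at a moving
point of the curve. For a suitable residue, the normalized Chern class of an
eigenline at the pole vanishes on all Hitchin fibers. Letting the eigenvalues
tend to zero then bounds the perversity of every product of tautological
classes. No support theorem, Fourier--Mukai transform, or algebra of Hecke
operators is needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

All varieties are complex, and cohomology has rational coefficients.

\subsection{The P=W conjecture}
This paper gives a short proof of the $P=W$ conjecture of
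de Cataldo--Hausel--Migliorini \cite{dCHM}, which was first established by
Maulik--Shen \cite{MS} and by Hausel--Mellit--Minets--Schiffmann \cite{HMMS}.

Fix a smooth connected projective curve $C$ of genus $g\geq2$ with canonical
bundle $K$, and coprime integers $n\geq1$ and $d$. Put $N=n^2(g-1)+1$. The
stable Higgs bundles $(E,\ \theta:E\to E\otimes K)$ of rank $n$ and degree $d$
form a smooth quasi-projective variety $M=M_{\mathrm{Dol}}$ of dimension $2N$.
The characteristic polynomial of $\theta$ defines the Hitchin map
\[
h:M\to A=\bigoplus_{i=1}^nH^0(C,K^{\otimes i}).
\]
It is proper, and its base and fibers have dimension $N$. Its \emph{perverse
filtration} is
\[
P_kH^m(M)=\mathrm{Im}\big\{H^m(A,\ptau_{\leq k+N}Rh_*\BQ_M)\to H^m(M)\big\}.
\]

By non-abelian Hodge theory \cite{Sim92}, $M$ is diffeomorphic to the twisted
character variety
\[
M_B=\Big\{(a_j,b_j)\in\GL_n(\BC)^{2g}:\ \prod_{j=1}^g[a_j,b_j]
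=e^{2\pi\sqrt{-1}d/n}\,\mathrm{Id}\Big\}/\!\!/\GL_n(\BC).
\]
We use this diffeomorphism to identify $H^*(M)$ with $H^*(M_B)$. We write
$W_\bullet$ and $F^\bullet$ for the weight and Hodge filtrations of $M_B$.

\begin{thm}[$P=W$ for $\GL_n$]\label{main}
For all $k,m\geq 0$,
\[
P_kH^m(M_{\mathrm{Dol}})=W_{2k}H^m(M_B)=W_{2k+1}H^m(M_B).
\]
\end{thm}

The cases $n=2$ and $g=2$ were settled in \cite{dCHM} and \cite{dCMS}
respectively. In general, results of Markman \cite{Mar} and Shende \cite{She}
turn the theorem into a statement about Chern classes, and Mellit's curious hard
Lefschetz theorem \cite{Mel} reduces that statement to an upper bound for the
perversity of their products. This bound is the main difficulty. In \cite{MS} it
comes from twisted Hitchin systems, global Springer theory, and a parabolic
extension of the support theorems of Ng\^o and Chaudouard--Laumon.
Maulik--Shen--Yin \cite{MSY} obtain it from Arinkin's Fourier--Mukai transform
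and Ng\^o's support theorem. It also follows by combining \cite{dCMS} with the
multiplicativity theorem of Wang--Wang--Yu \cite{WWY}, which rests on Ng\^o's
theory of weak abelian fibrations. The proof in \cite{HMMS} avoids \cite{Mel},
and instead extracts an $\mathfrak{sl}_2$-triple from a degeneration of an
algebra of Hecke operators. Su \cite{Su} treats reductive groups on punctured
curves. His $\mathfrak{sl}_2$-argument uses curious hard Lefschetz and an
analytic degeneration from flat connections to Higgs fields.

Here we derive the bound from the residue theorem and the $t$-exactness of
nearby cycles. If one quotes \cite{Mar,She,Mel}, as \cite{MS} does, the proof of
Theorem \ref{main} ends with Section \ref{sec3}. The optional Section
\ref{sec4} replaces the appeal to \cite{Mel} by one commutator computation. The
only inputs are then \cite{Mar,She} and standard facts about perverse sheaves
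and moduli of Higgs bundles.

\subsection{Idea of the proof}
There are three steps.
\begin{enumerate}
\item[Step 1.] \emph{Fiberwise trivial classes.} A class of degree $2$ which
vanishes on every fiber of a proper map raises perversity by at most $1$. This
bound persists under specialization in a smooth family, even if the vanishing
does not (Section \ref{sec1}).

\item[Step 2.] \emph{A moving pole.} We allow $\theta$ a simple pole at a
variable point $x\in C$. Its residue has eigenvalue $(n-1)t$ on a line
$L\subset E_x$ and acts by $-t$ on $E_x/L$. For $t\neq0$, the residue theorem
forces every spectral curve to be irreducible. We can therefore slide $L$ along
the spectral curve to each of the $n$ eigenlines over a general point of $C$. It
follows that $\ell=c_1(L)-c_1(E_x)/n$ vanishes on every Hitchin fiber. By
Step 1, $\ell$ raises perversity by at most $1$ at $t=0$.

\item[Step 3.] \emph{Removing the pole.} At $t=0$, the locus of zero residue is
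the projectivized universal bundle over $C\times M$. Through this
correspondence, $\ell^k$ acts as a nonzero multiple of the $k$-th normalized
Chern character. So the latter raises perversity by at most $k$.
\end{enumerate}
Section \ref{sec2} deduces Theorem \ref{main} from this last statement, and
Section \ref{sec3} carries out Steps 2 and 3.

Several of the ingredients come from earlier work. The reduction in Section
\ref{sec2}, and the plan of showing that a Chern root at a moving point acts by
zero on perverse cohomology sheaves, are those of \cite{MS}, which builds on Yun
\cite{Yun1,Yun2}. Generic residues, their degeneration, and the zero-residue
correspondence are used at fixed points of $C$ in \cite[Section 8]{HMMS}, and
again in \cite{MSY}. Su \cite{Su} adds and removes a flag at a moving puncture,
and shows that line bundles attached to his fixed punctures raise perversity by
at most $1$. The operator of Section \ref{sec4} is a Dolbeault analog of his
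lowering operator, and a relative of the one in \cite{HMMS}. Our contribution is
the observation that a pole placed \emph{at the moving point} makes the Chern
root vanish on all fibers, singular ones included, and that this already gives
the bound. It takes the place of the support theorem.

\section{Perverse filtrations and nearby cycles}\label{sec1}

The goal of this section is Proposition \ref{criterion}, a criterion for a class
of degree $2$ to raise perversity by at most $1$.

\subsection{Perverse filtrations}
Since we compare several maps, it is easiest not to normalize the index. For a
proper morphism $f:X\to B$, set
\[
P^f_i=\mathrm{Im}\big\{H^*(B,\ptau_{\leq i}Rf_*\BQ_X)\to H^*(X)\big\}.
\]
Thus $P_kH^*(M)=P^h_{k+N}$.

\begin{lem}\label{formal}
Let $f:X\to B$ be proper.
\begin{enumerate}
\item[(i)] If $\gamma\in H^s(X)$, then $\gamma\cdot P^f_i\subset P^f_{i+s}$.
\item[(ii)] Let $a:X'\to X$ be proper, with $X$ and $X'$ smooth of pure
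dimension, and put $c=\dim X-\dim X'$. Then
$a^*P^f_i\subset P^{f\circ a}_i$ and $a_*P^{f\circ a}_i\subset P^f_{i+2c}$.
\item[(iii)] Composing $f$ with a closed embedding $B\hookrightarrow B'$ does
not change $P^f_\bullet$.
\item[(iv)] For $\id\times f:C\times X\to C\times B$, we have
$P^{\id\times f}_{i+1}=H^*(C)\otimes P^f_i$.
\end{enumerate}
\end{lem}

\begin{proof}
A morphism $\CK\to\CK'[s]$ induces
$\ptau_{\leq i}\CK\to(\ptau_{\leq i+s}\CK')[s]$. For (i) and (ii), apply this to
the direct images under $f$ of $\gamma:\BQ_X\to\BQ_X[s]$, of
$\BQ_X\to Ra_*\BQ_{X'}$, and of the Gysin morphism
$Ra_*\BQ_{X'}\to\BQ_X[2c]$. Part (iii) holds because direct image under a closed
embedding is $t$-exact. Part (iv) follows from the K\"unneth formula and the
$t$-exactness of $\BQ_C[1]\boxtimes(-)$.
\end{proof}

\subsection{Nearby cycles}
Let $\psi:D^b_c(B\times\BA^1)\to D^b_c(B)$ be the nearby cycle functor at
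$0\in\BA^1$. We use three standard properties; see
\cite[Section 4.2 and Theorem 5.2.21]{Dim}. First, $\psi$ factors through
restriction to $B\times\BC^*$. Second, $\psi[-1]$ is $t$-exact. Third, the
natural map $\CK|_{B\times0}\to\psi\CK$ is an isomorphism if $\CK$ is the direct
image of $\BQ_X$ under a proper map $X\to B\times\BA^1$ with $X$ smooth over
$\BA^1$. Indeed, vanishing cycles commute with proper direct image, and a smooth
function has none.

\begin{prop}\label{criterion}
Let $(f,t):X\to B\times\BA^1$ be proper, with $t:X\to\BA^1$ smooth. Let
$f_0:X_0\to B$ be the restriction of $f$ to $X_0=t^{-1}(0)$. Suppose that
$\ell\in H^2(X)$ restricts to zero on the fiber over each point of
$B\times\BC^*$. Then, in $H^*(X_0)$,
\[
\ell\cdot P^{f_0}_i\subset P^{f_0}_{i+1}\qquad\text{for all }i.
\]
\end{prop}

\begin{proof}
Put $\CK=R(f,t)_*\BQ_X$, and regard $\ell$ as a morphism $\CK\to\CK[2]$. By
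proper base change, each point of $B\times\BC^*$ has an analytic neighborhood
$U$ such that $\ell$ vanishes in $H^2((f,t)^{-1}(U))$. The morphism $\ell$ is
then zero over $U$. Hence the image of
\[
\pH^i(\ell):\pH^i(\CK)\to\pH^{i+2}(\CK)
\]
is a perverse sheaf which vanishes on each such $U$. So $\pH^i(\ell)=0$ over
$B\times\BC^*$, for all $i$.

Put $\CK_0=Rf_{0*}\BQ_{X_0}=\CK|_{B\times0}$. The natural isomorphism
$\CK_0\simeq\psi\CK$ identifies $\psi(\ell)$ with the morphism
$\ell_0:\CK_0\to\CK_0[2]$ given by $\ell|_{X_0}$. Since $\psi[-1]$ is $t$-exact,
we get $\pH^i(\ell_0)=0$ for all $i$.

A morphism from an object of ${}^pD^{\leq i}$ to an object of ${}^pD^{\geq i}$
is determined by its effect on $\pH^i$. Therefore the composition
\[
\ptau_{\leq i}\CK_0\to\CK_0\xrightarrow{\ \ell_0\ }\CK_0[2]
\to\ptau_{\geq i}(\CK_0[2])
\]
is zero, and $\ptau_{\leq i}\CK_0\to\CK_0[2]$ factors through
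$\ptau_{\leq i-1}(\CK_0[2])=(\ptau_{\leq i+1}\CK_0)[2]$. Taking cohomology gives
the result.
\end{proof}

\section{Perversity of Chern classes}\label{sec2}

In this section we reduce Theorem \ref{main} to Theorem \ref{bound}, which
involves only the Dolbeault moduli space.

\subsection{Tautological classes}
For a vector bundle $E$ of rank $n$, define the normalized Chern character
\[
\kappa(E)=\sum_k\kappa_k(E)=\ch(E)\exp\big(-c_1(E)/n\big),
\qquad \deg\kappa_k(E)=2k.
\]
It does not change when $E$ is tensored with a line bundle, and $\kappa_1(E)=0$.
Let $\CU$ be a universal bundle on $C\times M$, and let $q:C\times M\to M$ be
the projection. The tautological classes are
\[
\kappa_k(\gamma)=q_*\big(\gamma\cdot\kappa_k(\CU)\big)\in H^*(M),
\qquad \gamma\in H^*(C),\quad k\geq2.
\]
Let $\SR\subset H^*(M)$ be the subalgebra that they generate. Let
$J\simeq\BQ^{2g}$ be the pullback of $H^1(\mathrm{Pic}^d(C))$ under the
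determinant map.

\begin{thm}[Markman \cite{Mar}, Shende \cite{She}]\label{generators}
We have $H^*(M)=\SR\otimes\bigwedge^*J$. Moreover, $J\subset W_2\cap F^1$ and
$\kappa_k(\gamma)\in W_{2k}\cap F^k$.
\end{thm}

These results are often stated for the $\PGL_n$ moduli space, whose cohomology
is $\SR$. The additional factor $\bigwedge^*J$ for $\GL_n$ is the cohomology of
the rank one character variety $(\BC^*)^{2g}$; see \cite[Theorem 2.2.12]{HRV}
and \cite[Section 0.3]{dCMS}.

Give weight $1$ to the elements of $J$ and weight $k$ to $\kappa_k(\gamma)$. Let
$H_{(k)}$ be the span of the monomials of total weight $k$. These subspaces span
$H^*(M)$, and $H_{(k)}\subset W_{2k}\cap F^k$. In any mixed Hodge structure, a
rational class in $W_{2k-1}\cap F^k$ is zero. It follows that
\begin{equation}\label{weights}
H^*(M)=\bigoplus_kH_{(k)},\qquad W_{2k}=W_{2k+1}=\bigoplus_{j\leq k}H_{(j)}.
\end{equation}

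We need one numerical fact about the weights. Define the \emph{mean} of a finite
increasing filtration $G_\bullet$ of $H^*(M)$ by
\[
\mu(G_\bullet)=\frac{1}{\dim H^*(M)}\sum_kk\dim\Gr^G_k.
\]

\begin{prop}\label{mean}
We have $\mu(W_{2\bullet})=N$.
\end{prop}

This is immediate from the curious hard Lefschetz theorem \cite{Mel}, which
provides isomorphisms
$\Gr^W_{2N-2j}H^m(M_B)\simeq\Gr^W_{2N+2j}H^{m+2j}(M_B)$ for all $m$ and all
$j\geq0$. Section \ref{sec4} contains an independent proof.

\subsection{The perversity bound}
Write $\mathbf h=\id\times h:C\times M\to C\times A$. The following theorem is
proved in Section \ref{sec3}.

\begin{thm}\label{bound}
For all $k\geq2$ and all $i$, we have
$\kappa_k(\CU)\cdot P^{\mathbf h}_i\subset P^{\mathbf h}_{i+k}$.
\end{thm}

\subsection{Theorem \ref{bound} implies Theorem \ref{main}}
Abbreviate $P_jH^*(M)$ to $P_j$, and let $\alpha\in P_j$. By Theorem \ref{bound}
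and Lemma \ref{formal}(iv),
\[
\kappa_k(\CU)\cdot q^*\alpha\in H^*(C)\otimes P_{j+k}.
\]
Multiplying by $\gamma$ and integrating over $C$, we obtain
$\kappa_k(\gamma)\cdot P_j\subset P_{j+k}$. Lemma \ref{formal}(i) gives
$J\cdot P_j\subset P_{j+1}$. Also $1\in P_0$: a perverse sheaf on $A$ has no
cohomology in degrees below $-N$, so $H^0(A,\ptau_{>N}Rh_*\BQ_M)=0$. Hence every
monomial of weight $k$ lies in $P_k$, and \eqref{weights} yields
\begin{equation}\label{inclusion}
W_{2k}=W_{2k+1}\subset P_k\qquad\text{for all }k.
\end{equation}

The decomposition theorem and the relative hard Lefschetz theorem \cite{BBD},
applied to the projective map $h$, give $\dim\Gr^P_{N-j}=\dim\Gr^P_{N+j}$. Thus
$\mu(P_\bullet)=N$. Summation by parts and Proposition \ref{mean} now give
\[
\sum_k(\dim P_k-\dim W_{2k})
=\big(\mu(W_{2\bullet})-\mu(P_\bullet)\big)\dim H^*(M)=0.
\]
So each inclusion \eqref{inclusion} is an equality. Both filtrations are graded
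by cohomological degree, and Theorem \ref{main} follows. \qed

\section{Higgs bundles with a moving pole}\label{sec3}

In this section we construct a family satisfying the hypotheses of Proposition
\ref{criterion}, and deduce Theorem \ref{bound}. If $n=1$, then
$\kappa_k(\CU)=0$ for $k\geq2$, and both Theorem \ref{bound} and Proposition
\ref{mean} are trivial. We assume $n\geq2$ from now on.

\subsection{The moduli space}
Let $\CM\to C$ be the relative moduli space whose fiber over $x$ parameterizes
stable pairs $(E,\ \theta:E\to E\otimes K(x))$ of rank $n$ and degree $d$
\cite[Theorem 4.7]{Sim94}. Since $n$ and $d$ are coprime, it is a fine moduli
space and there are no strictly semistable pairs. Let $B\to C$ be the vector
bundle with fibers
\[
B_x=\bigoplus_{i=1}^nH^0\big(C,K(x)^{\otimes i}\big).
\]
It contains $C\times A$ as a subbundle.

The Hitchin map $\CM\to B$ is proper. For Higgs fields with values in a fixed
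line bundle $\CG$, properness is \cite[Theorem 6.1]{Nit}, and our case reduces
to that one. Indeed, take $\CG$ of large degree. On a Zariski neighborhood $U$
of any point of $C$ we can choose a family of injections
$K(x)\hookrightarrow\CG$, $x\in U$. They identify $\CM|_U$ with a closed
subscheme of the product of $U$ and the moduli space of stable $\CG$-valued
pairs, compatibly with the Hitchin maps.

Let $Y$ be the moduli space of tuples $(x,t,E,\theta,L)$, where
$(x,E,\theta)\in\CM$, $t\in\BA^1$, and $L\subset E_x$ is a line, such that the
residue $\rho=\mathrm{res}_x\theta\in\mathrm{End}(E_x)$ satisfies
\begin{equation}\label{residue}
\rho|_L=(n-1)t\cdot\id_L,\qquad(\rho+t)(E_x)\subset L.
\end{equation}
In particular $\tr\rho=0$. The scheme $Y$ is closed in a $\BP^{n-1}$-bundle over
$\CM\times\BA^1$. Hence the Hitchin map $f:Y\to B$ and the function $t$ define a
proper morphism
\[
(f,t):Y\to B\times\BA^1.
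\]
We also write $L\subset E_x$ for the tautological bundles on $Y$, and set
\[
\ell=c_1(L)-c_1(E_x)/n\in H^2(Y).
\]

\begin{prop}\label{smooth}
The morphism $(x,t):Y\to C\times\BA^1$ is smooth of relative dimension
$2N+2(n-1)$.
\end{prop}

\begin{proof}
This is the usual deformation theory of parabolic Higgs bundles. Fix a point of
$Y$. Let $\Fp\subset\mathcal{E}nd(E)$ be the sheaf of endomorphisms whose value
at $x$ preserves $L$. Let $\Fn\subset\Fp$ consist of those whose value at $x$
kills $L$ and has image in $L$. The trace pairing identifies $\Fn\otimes K(x)$
with $\Fp^\vee\otimes K$. By \eqref{residue}, the bracket with $\theta$ defines
a map
\[
\ad_\theta:\Fp\to\Fn\otimes K(x),
\]
which is skew-symmetric for this pairing. By stability, the kernel of
$H^0(\ad_\theta)$ is $\BC\cdot\id$. Serre duality therefore gives an exact
sequence
\begin{equation}\label{serre}
H^1(\Fp)\xrightarrow{\ \ad_\theta\ }H^1(\Fn\otimes K(x))
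\xrightarrow{\ \tr\ }H^1(K)\to0.
\end{equation}

Let $\Lambda'\to\Lambda$ be a surjection of Artinian local $\BC$-algebras with
one-dimensional kernel. Suppose we are given a deformation of our point over
$\Lambda$, and a lift of $(x,t)$ to $\Lambda'$. Since $C$ is a curve, $(E,L)$
lifts to $\Lambda'$. On an affine cover of $C$, the Higgs field has lifts
$\theta_a$ satisfying \eqref{residue}. Their differences define a class
$o\in H^1(\Fn\otimes K(x))$. The forms $\tr\theta_a$ have zero residue, so they
are regular. They are local lifts of $\tr\theta\in H^0(K)\otimes\Lambda$, which
also has a global lift. Hence $\tr o=0$. Changing the lift of $(E,L)$ by
$\xi\in H^1(\Fp)$ changes $o$ by $\pm\ad_\theta(\xi)$, so by \eqref{serre} we
can arrange that $o=0$. Then $\theta$ lifts globally, which proves smoothness.

The relative tangent space is the first hypercohomology of the two-term complex
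$\ad_\theta$. The zeroth and second hypercohomology are one-dimensional, so the
first has dimension $2-2\chi(\Fp)$. Finally, $\chi(\Fp)=n^2(1-g)-(n-1)$.
\end{proof}

\subsection{Vanishing on Hitchin fibers}
The next proposition is the key point of the paper.

\begin{prop}\label{vanishing}
Let $S$ be a nonempty fiber of $(f,t)$ over a point with $t\neq0$. Then the
corresponding spectral curve is integral, and $\ell|_S=0$ in $H^2(S)$.
\end{prop}

\begin{proof}
The pole $x$ and the characteristic polynomial $p(z)$ of $\theta$ are constant
on $S$. Trivialize $K(x)|_x$ by the residue. By \eqref{residue}, the value of
$p(z)$ at $x$ is
\[
\big(z-(n-1)t\big)(z+t)^{n-1}.
\]
Consider a monic factor of $p(z)$ of degree $r$ over the function field of $C$.
Since $C$ is normal, its coefficients are regular sections of the bundles
$K(x)^{\otimes i}$. The sum of its roots is thus a section of $K(x)$, whose
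residue at $x$ is zero by the residue theorem. But this residue equals $-rt$ or
$(n-r)t$. So $r=0$ or $r=n$. Hence $p(z)$ is irreducible, and the spectral curve
$\Sigma=\{p(z)=0\}\subset\mathrm{Tot}(K(x))$ is integral.

Let $\Sigma^\circ\subset\Sigma$ be the Zariski open set of points $(y,z)$ such
that $z$ is a simple root of $p$ at $y\in C$. It is path connected because
$\Sigma$ is irreducible. It contains the point $s_0=(x,(n-1)t)$, as well as all
$n$ points $s_1,\dots,s_n$ over a general $y\in C$. On $\Sigma^\circ\times S$,
the eigenspaces $\ker(\theta_y-z)\subset E_y$ form a line bundle $\CN$. By
homotopy invariance, the class
\[
\lambda=c_1\big(\CN|_{\{s\}\times S}\big)\in H^2(S)
\]
does not depend on $s\in\Sigma^\circ$. Taking $s=s_0$ gives $c_1(L)=\lambda$ on
$S$. On the other hand, $E_y=\bigoplus_{j=1}^n\CN|_{\{s_j\}\times S}$ as bundles
on $S$. Since $C$ is path connected, $c_1(E_x)=c_1(E_y)=n\lambda$. Therefore
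$\ell|_S=0$.
\end{proof}

\subsection{Proof of Theorem \ref{bound}}
Let $f_0:Y_0\to B$ be the restriction of $f$ to $Y_0=\{t=0\}$. Propositions
\ref{smooth} and \ref{vanishing} verify the hypotheses of Proposition
\ref{criterion}, so
\begin{equation}\label{ell}
\ell\cdot P^{f_0}_i\subset P^{f_0}_{i+1}.
\end{equation}

Consider the bundle $V=\mathcal{H}om(E_x/L,L)$ of rank $n-1$ on $Y$, and put
$\varepsilon=c_{n-1}(V)$. On $Y_0$, the residue $\rho$ is a section of $V$. Its
zero scheme $Z$ parameterizes a point $x$, a stable Higgs bundle without pole,
and an arbitrary line $L\subset E_x$. Thus $Z$ is the bundle $\BP(\CU)$ of lines
in $\CU$, and we have a commutative diagram
\[
\begin{tikzcd}
C\times M\arrow[d,"\mathbf h"']
& Z\arrow[l,"\pi"']\arrow[r,hook,"\iota"]
& Y_0\arrow[d,"f_0"]\\
C\times A\arrow[rr,hook] && B.
\end{tikzcd}
\]
The varieties $Z$ and $Y_0$ are smooth, of dimensions $2N+n$ and $2N+2n-1$. So
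the codimension of $Z$ equals the rank of $V$, and its normal bundle is
$V|_Z=T_\pi^\vee$. In particular $\iota_*1=\varepsilon|_{Y_0}$, and
$\iota^*\iota_*$ is multiplication by $\varepsilon|_Z$.

We claim that, for $k\geq0$,
\begin{equation}\label{push}
\pi_*\big((\ell^k\varepsilon)|_Z\big)=(-1)^{n-1}k!\,\kappa_k(\CU).
\end{equation}
This is a general identity for projective bundles, so by the splitting principle
we may assume that $\CU=\bigoplus_jL_j$ is a sum of line bundles. A diagonal
matrix with distinct entries then gives a section of $T_\pi$ which vanishes
transversally along the $n$ sections $\BP(L_j)$. Hence
\[
\pi_*\big(\ell^kc_{n-1}(T_\pi)\big)
=\sum_j\big(c_1(L_j)-c_1(\CU)/n\big)^k=k!\,\kappa_k(\CU),
\]
which proves \eqref{push}.

Now let $\alpha\in P^{\mathbf h}_i$. By \eqref{push} and the projection formula,
\[
(-1)^{n-1}k!\,\kappa_k(\CU)\cdot\alpha
=\pi_*\iota^*\big(\ell^k\cdot\iota_*\pi^*\alpha\big).
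\]
We follow the perverse index on the right, using Lemma \ref{formal}(ii) and
(iii). The two pullbacks preserve it, $\iota_*$ adds $2(n-1)$, and $\pi_*$
subtracts $2(n-1)$. By \eqref{ell}, multiplication by $\ell^k$ adds $k$. So the
right side lies in $P^{\mathbf h}_{i+k}$. This proves Theorem \ref{bound}, and
with it Theorem \ref{main}. \qed

\section{The mean weight}\label{sec4}

This section is needed only by a reader who prefers not to quote \cite{Mel}. We
prove Proposition \ref{mean} by writing the weight grading of $\SR$, shifted by
a constant, as a commutator, and then taking the trace. Commutators of this kind
appear in \cite{HMMS,Su}.

\subsection{A derivation}
Put $Y^\times=Y\setminus Y_0$.

\begin{lem}\label{restrict}
The restriction $H^*(Y)\to H^*(Y_0)$ is bijective, and the restriction
$H^*(Y)\to H^*(Y^\times)$ is injective.
\end{lem}

\begin{proof}
Scaling $(\theta,t)$ defines a $\BC^*$-action on $Y$. It covers an action with
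positive weights on the vector bundle $B\times\BA^1$ over $C$. So $Y$ is
homotopy equivalent to the preimage of an arbitrarily small disc bundle. Since
$(f,t)$ is proper, $H^*(Y)$ restricts isomorphically to the cohomology of the
preimage of the zero section. This preimage lies in $Y_0$, and the same argument
applies to $Y_0$. This proves the first claim.

A class vanishing on $Y^\times$ is a Gysin pushforward from $Y_0$. The normal
bundle of $Y_0$ is trivial, so the class restricts to zero on $Y_0$. It is then
zero by the first claim.
\end{proof}

Let $\CE$ be the universal bundle on $C\times Y$. Define
$\widetilde\kappa_k(\gamma)\in H^*(Y)$ by the same formula as
$\kappa_k(\gamma)$, with $\CE$ in place of $\CU$. Its restriction to $Z$ is
$\pi^*q^*\kappa_k(\gamma)$. Let $\widetilde\SR\subset H^*(Y)$ be the subalgebra
generated by these classes, by $\ell$, and by $x^*H^*(C)$. It contains
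$\omega=x^*c_1(T_C)$. Restricting the K\"unneth decomposition of $\kappa(\CE)$
to the graph $\Gamma\subset C\times Y$ of $x$ shows that it contains all
$\kappa_k(E_x)$, and hence the Chern classes of $V$.

\begin{lem}\label{derivation}
There is a derivation $D$ of $\widetilde\SR$, of degree zero, such that
\[
D\widetilde\kappa_k(\gamma)
=x^*\gamma\cdot\Big(\kappa_{k-1}(E_x)-\frac{n\,\ell^{k-1}}{(k-1)!}\Big),
\qquad D\ell=(1-n)\omega,\qquad D\varepsilon=-n\,\omega\,c_{n-2}(V).
\]
\end{lem}

\begin{proof}
Over $Y^\times$, the eigenvalue $(n-1)t$ of $\rho$ is simple. By Hensel's lemma,
the completion of $\CE$ along $\Gamma$ has a canonical $\theta$-invariant
splitting $\CE'\oplus\CE''$ with $\CE'|_\Gamma=L$. For an integer $m\geq0$, set
\[
\CE_m=\ker\big(\CE\to\CE'|_{mn\Gamma}\big)\otimes\CO(m\Gamma).
\]
This bundle agrees with $\CE$ away from $\Gamma$, and its completion along
$\Gamma$ is $\CE'(m(1-n)\Gamma)\oplus\CE''(m\Gamma)$. In particular it has the
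same determinant as $\CE$. It inherits a Higgs field, which satisfies
\eqref{residue} for the line given by the first summand. The spectral curves are
unchanged, hence integral by Proposition \ref{vanishing}, so stability is
automatic. We obtain a morphism $\sigma_m:Y^\times\to Y^\times$ over $C$, with
$\sigma_0=\id$.

Let $\delta\in H^2(C\times Y)$ be the class of $\Gamma$, so that
$\delta|_\Gamma=\omega$. The sheaf $\CE'|_{mn\Gamma}$ has a filtration with
quotients $L\otimes\CO_\Gamma(-j\Gamma)$ for $0\leq j<mn$. Its Chern character
is therefore $e^{c_1(L)}(1-e^{-mn\delta})$. Using
$\delta\cdot\ch(\CE)=\delta\cdot\ch(E_x)$, we find
\begin{gather*}
(\id\times\sigma_m)^*\kappa(\CE)=\kappa(\CE_m)
=e^{m\delta}\big(\kappa(\CE)-e^{\ell}(1-e^{-mn\delta})\big),\\
\sigma_m^*\ell=\ell+m(1-n)\omega,\qquad
\sigma_m^*V\simeq V\otimes(x^*T_C)^{\otimes(-mn)}.
\end{gather*}
By Lemma \ref{restrict}, we may view $\widetilde\SR$ inside $H^*(Y^\times)$. The
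classes $\delta$ and $\kappa(\CE)$ lie in $H^*(C)\otimes\widetilde\SR$. So these
formulas show that, for each $u\in\widetilde\SR$, the class $\sigma_m^*u$ is a
polynomial in $m$ with coefficients in $\widetilde\SR$. Let $Du$ be the
coefficient of $m$. Then $D$ is a derivation, because each $\sigma_m^*$ is a
ring homomorphism. Taking linear terms above gives the stated values.
\end{proof}

\subsection{Proof of Proposition \ref{mean}}
For $u\in\widetilde\SR$, put
\[
I(u)=(-1)^{n-1}q_*\pi_*(u|_Z).
\]
This class lies in $\SR$, since each $\pi_*(\ell^j|_Z)$ is a polynomial in the
classes $\kappa_k(\CU)$. Given $\alpha\in\SR$, write it as a polynomial in the
$\kappa_k(\gamma)$, and let $\widetilde\alpha$ be the same polynomial in the
$\widetilde\kappa_k(\gamma)$. The projection formula gives
$I(\widetilde\alpha u)=\alpha I(u)$. The class $\varepsilon\widetilde\alpha$
restricts to $\iota_*\pi^*q^*\alpha$ on $Y_0$, so by Lemma \ref{restrict} it
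depends only on $\alpha$. We can therefore define a linear map
\[
\Phi:\SR\to\SR,\qquad\Phi(\alpha)=I\big(D^2(\varepsilon\widetilde\alpha)\big).
\]

Let $\eta=\kappa_2(1)$. Lemma \ref{derivation} gives $D\widetilde\eta=-n\ell$
and $D^2\widetilde\eta=n(n-1)\omega$. By the Leibniz rule,
\begin{equation}\label{commutator}
\Phi(\eta\alpha)-\eta\,\Phi(\alpha)
=-2n\,I(\ell\varepsilon\,D\widetilde\alpha)
+\big(n(n-1)I(\omega\varepsilon)-2n\,I(\ell\,D\varepsilon)\big)\alpha.
\end{equation}

Let $w:\SR\to\SR$ multiply each monomial by its weight; this is well defined by
\eqref{weights}. Lemma \ref{derivation}, formula \eqref{push}, and the vanishing
of $\kappa_1(\CU)$ give
$I(\ell\varepsilon\,D\widetilde\kappa_k(\gamma))=-nk\,\kappa_k(\gamma)$. Since
$D$ is a derivation, it follows that
\[
I(\ell\varepsilon\,D\widetilde\alpha)=-n\,w(\alpha).
\]
The other two values of $I$ in \eqref{commutator} lie in $H^0(M)=\BQ$. On a
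fiber $\BP^{n-1}$ of $\pi$, the class $\ell$ is minus the hyperplane class, and
$V$ is the cotangent bundle. Hence
\[
I(\omega\varepsilon)=(2-2g)\,n,\qquad
I(\ell\,D\varepsilon)=-(2-2g)\,n\binom n2.
\]
Substituting into \eqref{commutator}, we obtain the identity of operators on
$\SR$
\[
[\Phi,\eta]=2n^2\big(w-(n^2-1)(g-1)\big).
\]

A commutator on the finite-dimensional space $\SR$ has trace zero. So the mean
weight of $\SR$ is $(n^2-1)(g-1)$. The mean weight of $\bigwedge^*J$ is $g$, and
means add under tensor product. By Theorem \ref{generators} and \eqref{weights},
\[
\mu(W_{2\bullet})=(n^2-1)(g-1)+g=N.
\]
This proves Proposition \ref{mean}. \qed

\end{document}
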